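\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\title{Porous Medium Type Reaction-Diffusion Equation:\\ Uniform Smoothness and Asymptotic Shape of Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
\[
\partial_t\rho=\Delta\rho^m+\rho g(\rho),\qquad (x,t)\in\R^n\times\R_+,\quad n\ge2,\quad m>1,
\]
with a monostable reaction and arbitrary bounded, compactly supported initial data. Once the positivity set contains the convex hull of the initial support, the pressure is Lipschitz and non-degenerate and the free boundary is $C^\infty$. All the estimates are uniform as $t\to\infty$. If the saturated state is linearly stable, the free boundary is located at $|x|=c_*t-(n-1)c^*\log t+s(x/|x|)+o(1)$ for a Lipschitz function $s$, and the solution converges uniformly to the correspondingly shifted sharp wave. Moreover, the support becomes strictly convex in finite time. No symmetry or non-degeneracy of the data is assumed. The results cover the Fisher-KPP equation and the tumor growth model for every $m>1$.
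\end{abstract}

\noindent 2020 {\bf MSC.} 35B40; 35B65; 35C07; 35K57; 35K65; 35R35.

\section{Introduction}
A population or a tissue that moves away from crowded regions, and stops growing at a critical density $\rho_M>0$, is described by the Cauchy problem
\begin{equation}\label{de}
\partial_t\rho=\Delta\rho^m+\rho g(\rho)\quad\text{in }\R^n\times\R_+,\qquad \rho(\cdot,0)=\rho_0 .
\end{equation}
Throughout, $n\geq2$, $m>1$, and $\rho_0\ge0$ is bounded, compactly supported and nontrivial. Set
\[
k:=m-1,\qquad P:=\tfrac mk\rho^{k},\qquad P_M:=\tfrac mk\rho_M^k,\qquad G(P):=g(\rho),\qquad F(P):=kPG(P).
\]
The pressure $P$ satisfies
\begin{equation}\label{pe}
\N[P]:=P_t-kP\Delta P-|\nabla P|^2-F(P)=0
\end{equation}
in $\Omega:=\{P>0\}$. The sections $\Omega(t):=\{x:P(x,t)>0\}$ are bounded, and $\Gamma:=\partial\Omega\cap\{t>0\}$ is the free boundary. The main examples are the tumor growth model $G=P_M-P$ of \cite{PQV} and the Fisher-KPP equation $g=1-\rho$.

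For the porous medium equation ($g\equiv0$), eventual Lipschitz and $C^{1,\alpha}$ regularity of $\Gamma$ were proved in \cite{CVW,CW}. The theory of higher regularity is due to Daskalopoulos and Hamilton \cite{DH} and Koch \cite{Ko}. Kienzler, Koch and V\'azquez \cite{KKV} obtained eventual smoothness without non-degeneracy of the data. Liu, Wang and Zhou \cite{LWZ} recently showed that local cone monotonicity alone implies smoothness outside the initial support. Drifts were treated by Kim and Zhang \cite{KZ}.

Less is known when a reaction is present. Higher regularity in one dimension is established in \cite{LL}. For $n\ge2$ the closest work is that of He \cite{He}. After the time $T_0$ at which the support covers a ball containing $\supp\rho_0$, it gives
\begin{equation}\label{he}
|\nabla P|\le C\max\{1,|x|\},\qquad |P_t|\le C\max\{1,|x|^2\},
\end{equation}
and shows that $\Gamma$ is locally $C^{1,\alpha}$. It requires $G'\le0$, $G-PG'\ge0$, a Lipschitz initial domain, and a lower bound for the initial pressure near the boundary of that domain. Since the front escapes to infinity, the bounds \eqref{he} deteriorate on $\Gamma$ as time grows.

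Concerning large times, Du, Quir\'os and Zhou \cite{DQZ} proved that radial solutions of the Fisher-KPP equation converge to the sharp wave with a logarithmic delay. General reactions are studied in \cite{Ga,DGQ}. For nonradial data, these results locate $\Gamma$ only in a shell of bounded thickness. Convergence with a direction-dependent shift is known for semilinear equations \cite{Ya,RRR}. Eventual concavity of the pressure is known for $g\equiv0$ \cite{LV}, where the limit profile is self-similar.

We improve both main theorems of \cite{He}. The bounds \eqref{he} become uniform, $C^{1,\alpha}$ becomes $C^\infty$ with uniform estimates, and the conditions on the data and the monotonicity of $G$ are removed. Uniformity allows us to pass to the limit along the front, which leads to the asymptotics of nonradial solutions and to eventual convexity. The first step is to show that the front has bounded width. Maximum principle arguments for the linearized equation can then be restarted at every time, with the same constants.

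Solutions are bounded weak solutions, continuous for $t>0$. We use freely their existence, uniqueness and local equicontinuity, and the comparison principle in $\R^n$, in cylinders and in uniformly moving half-spaces; see \cite{ACP,PV,Va}. In particular $P\le M:=\max\{P_M,\|P(\cdot,0)\|_\infty\}$. We write
\[
x=(y,x_n),\qquad A_r(x,t):=B_r(x)\times[t-r,t+r],\qquad K:=\text{the convex hull of }\supp\rho_0,
\]
with closed balls $B_r$, and we fix $R_0$ with $K\subset B_{R_0}$.

\medskip
\noindent\emph{Organization of this paper.} Section~\ref{mr} states the results. Section~\ref{lt} bounds the width of the front. Section~\ref{lc} proves the uniform Lipschitz and non-degeneracy estimates, and Section~\ref{fb} the smoothness of $\Gamma$. Section~\ref{as} determines its asymptotic shape.

\section{Main results}\label{mr}
We always assume that $G\in C([0,\infty))\cap C^1((0,\infty))$ and that, for some $K_G>0$,
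\begin{equation}\label{G}
G>0\ \text{ on }[0,P_M),\qquad G<0\ \text{ on }(P_M,\infty),\qquad -\frac{K_G}{P}\le G'(P)\le K_G\ \text{ on }(0,1].
\end{equation}
Then $F$ and $\rho g(\rho)$ are locally Lipschitz on $[0,\infty)$. Both examples above satisfy \eqref{G} and $G'(P_M)<0$ for all $m>1$. Define
\[
T_K:=\inf\{t>0:K\subset\Omega(t)\},
\]
which is finite by Lemma~\ref{inv}.

\begin{theorem}[Uniform sharp continuity]\label{t1}
For every $\delta>0$ there are $\Lambda,r_0>0$ such that
\[
|\nabla P|+|P_t|\le\Lambda\quad\text{a.e. in }\R^n\times[T_K+\delta,\infty).
\]
Moreover, for every $(x_0,t_0)\in\Gamma$ with $t_0\ge T_K+\delta$ there is a unit vector $\mu$ such that
\[
\mu\cdot\nabla P\ge\Lambda^{-1},\qquad P_t\ge\Lambda^{-1}\qquad\text{in }\Omega\cap A_{r_0}(x_0,t_0).
\]
\end{theorem}

\begin{theorem}[Uniform smoothness of free boundary]\label{t2}
The set $\Gamma\cap\{t>T_K\}$ is a $C^\infty$ hypersurface, on which $P_t=|\nabla P|^2$. For every $\delta>0$ there is $r_1>0$ such that the following holds at each $(x_0,t_0)\in\Gamma$ with $t_0\ge T_K+\delta$, with bounds independent of $(x_0,t_0)$.
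\begin{itemize}
\item[(1)] After a rotation, $\Omega$ coincides in $A_{r_1}(x_0,t_0)$ with $\{x_n>f_0(y,t)\}$, and every derivative of $f_0$ is bounded.
\item[(2)] $P\in C^{1,1}(\overline\Omega\cap A_{r_1}(x_0,t_0))$. If $G$ and $PG'$ belong to $C^\gamma([0,1])$, where $\gamma>0$ is not an integer or $\gamma=\infty$, then $P\in C^{2+\gamma}(\overline\Omega\cap A_{r_1}(x_0,t_0))$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
Under the hypotheses of \cite{He} the support expands strictly, so $T_K\le T_0$. Note that $\Gamma$ is $C^\infty$ although $G$ is only $C^1$. The pressure is $C^\infty$ up to $\Gamma$ for the tumor growth model, and for the Fisher-KPP equation when $1/k\in\mathbb N$. For the other Fisher-KPP exponents it is $C^{2+1/k}$. This is optimal: more regularity would give $P_t-kP\Delta P-|\nabla P|^2$ a Taylor expansion at $\Gamma$ of order greater than $1+1/k$, which $F(P)$ does not have.
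\end{remark}

The sharp traveling wave is described by the unique pair $(c_*,w)$, with $w\in C([0,P_M])$, such that
\begin{equation}\label{tw}
kzw'+w+\frac{F(z)}{w}=c_*\ \text{ in }(0,P_M),\qquad w>0\ \text{ on }[0,P_M),\qquad w(P_M)=0 .
\end{equation}
Existence and uniqueness are classical (see \cite{Ga}); they are recovered in Lemma~\ref{wave}. The pressure profile $\phi$ is given by $\phi=0$ on $[0,\infty)$ and $\phi'=-w(\phi)$ on $(-\infty,0)$. As in \cite{DQZ}, put
\begin{equation}\label{beta}
\Psi(z):=z^{1/k}\exp\Big(-\int_0^z\frac{G}{w^2}\Big),\qquad
\beta:=\frac{k\int_0^{P_M}\Psi\,dz}{\int_0^{P_M}z^{-1}\Psi\,dz},\qquad c^*:=\frac{\beta}{c_*},
\end{equation}
and $\ell(t):=c_*t-(n-1)c^*\log t$.

\begin{theorem}[Asymptotic shape]\label{t3}
Assume in addition that $G'(P_M)<0$. For large $t$ we have $\Omega(t)=\{r\theta:\theta\in\mathbb S^{n-1},\ 0\le r<R(\theta,t)\}$ with $R$ smooth, and the following holds.
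\begin{itemize}
\item[(1)] There is a Lipschitz function $s$ on $\mathbb S^{n-1}$ such that, as $t\to\infty$,
\[
\sup_\theta|R(\theta,t)-\ell(t)-s(\theta)|\to0,\qquad
\sup_{x\ne0}\big|P(x,t)-\phi\big(|x|-\ell(t)-s(x/|x|)\big)\big|\to0 .
\]
\item[(2)] Let $p_1<P_M$. For all large $t$, the sets $\{P(\cdot,t)>p\}$ with $0\le p\le p_1$ are strictly convex. All principal curvatures of their boundaries equal $(1+o(1))/(c_*t)$, uniformly as $t\to\infty$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
Translates of radial solutions show that $s$ need not be constant. We do not prove that $s$ is better than Lipschitz. We also make no claim for $t\le T_K$; in particular, we do not extend the purely local criterion of \cite{LWZ} to \eqref{de}.
\end{remark}

\section{Large time behaviors}\label{lt}
All our barriers $Q\ge0$ are locally Lipschitz, are classical in $\{Q>0\}$, and satisfy $|\{0<Q<\eps\}|=O(\eps)$ locally. For such $Q$, the inequality $\N[Q]\ge0$ (resp.\ $\le0$) in $\{Q>0\}$ makes $Q$ a weak supersolution (resp.\ subsolution). Indeed, multiplying the inequality for the density by a cut-off $\chi(Q/\eps)$ produces errors of size $O(\eps^{1/k})$.

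\paragraph{Approximation and basic estimates.}
Let $\eta_\eps$ be a radially nonincreasing mollifier supported in $B_\eps$. The \emph{approximation issued at $\tau\ge0$} is the solution $P^\eps$ with
\[
P^\eps(\cdot,\tau)=P(\cdot,\tau)*\eta_\eps+\eps ,
\]
in which $G$ is replaced by a mollification of $G(\cdot+\eps)$. The bounds on $G'$ in \eqref{G} hold uniformly in $\eps$. The function $P^\eps$ is smooth and at most $M+1$. On bounded time intervals it has a positive lower bound, and $\nabla P^\eps,D^2P^\eps\to0$ as $|x|\to\infty$. For $t>\tau$ it converges to $P$ locally uniformly, and in $C^{2,1}_{loc}(\Omega)$. We drop the index $\eps$ in computations.

\begin{lemma}[Aronson-B\'enilan estimate]\label{ab}
For every $t_*>0$ there is $C_0$ such that, for $t\ge t_*$,
\begin{equation}\label{AB}
\Delta P\ge-C_0,\qquad P_t\ge|\nabla P|^2-C_0P .
\end{equation}
This holds for $P$ (in distributions and in $\Omega$, respectively), and for the approximations issued at $0$ or at any $\tau\ge t_*$.
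\end{lemma}
\begin{proof}
We modify the computation of \cite{AB,PQV}. Let $L_0:=\partial_t-kP\Delta-2m\nabla P\cdot\nabla$ and $u:=\Delta P+G(P)$. Then
\[
L_0u=ku^2-k(G-PG')u+2|D^2P|^2-G'|\nabla P|^2,\qquad L_0P=F-(2m-1)|\nabla P|^2 .
\]
Choose $N\ge\max\{0,\sup_{(0,M+1]}G'\}$. Then $\tilde u:=u-NP$ satisfies $L_0\tilde u\ge\frac k2\tilde u^2-C$. For the approximation issued at $0$, this gives $\tilde u\ge-\frac2{kt}-C$, and the bound passes to $P$. The datum of an approximation issued at $\tau\ge t_*$ therefore has Laplacian bounded below, and the differential inequality preserves such a bound. The second inequality in \eqref{AB} follows from \eqref{pe}.
\end{proof}
In particular $e^{C_0t}P$ is nondecreasing in $t\ge t_*$, and so is $\Omega(t)$. The next lemma is the usual consequence of Alexandrov reflection; compare \cite{Jo,CVW}.

\begin{lemma}[Reflection]\label{refl}
The solution and the approximations issued at $0$ have the following properties.
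\begin{itemize}
\item[(a)] If $x\notin K$ and $P(x,t)>0$, then $\nabla P(x,t)=a(\bar x-x)$ for some $a\ge0$ and $\bar x\in K$.
\item[(b)] $P(x,t)\ge P(x',t)$ whenever $|x'|\ge|x|+2R_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H$ be an open half-space disjoint from $K$, and let $x^*$ be the reflection of $x$ in $\partial H$. The inequality $P(x,t)\le P(x^*,t)$ for $x\in H$ holds at $t=0$ and is preserved by convolution with $\eta_\eps$. By comparison it holds for all $t$. In (b), the bisector of $x$ and $x'$ is at distance at least $R_0$ from the origin, so (b) follows. Differentiating on $\partial H$, we get $e\cdot\nabla P(x,t)\le0$ whenever $e\cdot(\bar x-x)\le0$ for all $\bar x\in K$. Thus $\nabla P$ belongs to the closed convex cone generated by $K-x$, which is (a).
\end{proof}

\paragraph{Width of the front.}
Set $C_F:=k\max G$ and $R_+(t):=\max\{|x|:x\in\supp P(\cdot,t)\}$.

\begin{lemma}\label{plane}
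Let $|e|=1$ and let $p,v>0$ satisfy $v^2\ge4C_Fp$. Suppose that $P(\cdot,t_1)=0$ on $\{x\cdot e>b\}$, and that $P\le p$ on $\{x\cdot e=b+v(t-t_1)\}$ for $t_1\le t\le t_2$. Then $P(\cdot,t_2)=0$ on $\{x\cdot e\ge b+v(t_2-t_1)+2p/v\}$.
\end{lemma}
\begin{proof}
In the moving half-space, compare $P$ with $Q=\big(p-\frac v2(x\cdot e-b-v(t-t_1))\big)_+$. Where $Q>0$ we have $\N[Q]\ge v^2/4-C_Fp\ge0$.
\end{proof}
Taking $p=M$, we see that $\supp P(\cdot,t)$ lies within $C\sqrt t$ of $K$ for small $t$, and that
\begin{equation}\label{speed}
R_+(t+T)\le R_+(t)+C(T+1).
\end{equation}

\begin{lemma}[Invasion]\label{inv}
We have $\limsup_{t\to\infty}\sup_xP\le P_M$, and $P\to P_M$ locally uniformly. For all $p,\eps,r>0$ there is $T$ such that
\begin{equation}\label{H}
P(\cdot,t_1)\ge p\ \text{ on }B_1(x_1)\quad\Longrightarrow\quad P\ge P_M-\eps\ \text{ on }B_r(x_1)\times[t_1+T,\infty).
\end{equation}
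\end{lemma}
\begin{proof}
The argument is that of \cite{AW}. The upper bound follows by comparison with $\dot p=F(p)$. Let $\varphi_1>0$ be the first Dirichlet eigenfunction of a ball on which $P(\cdot,t_1)$ is bounded below by a positive constant, extended by zero. Since $m>1$ and $g(0)>0$, the function $\underline\rho=(a\varphi_1)^{1/m}$ is a stationary subsolution below $\rho(\cdot,t_1)$ for small $a>0$.

The solution starting from $\underline\rho$ increases locally uniformly to a stationary solution $\rho_\infty\le\rho_M$. As $\rho_\infty^m$ is superharmonic, $\rho_\infty>0$. Sliding $\underline\rho$ and using the strong maximum principle gives $\inf\rho_\infty>0$. Comparison with the ordinary differential equation then gives $\rho_\infty\equiv\rho_M$. Applying this convergence to the initial pressure $p\mathbf 1_{B_1}$ yields \eqref{H}.
\end{proof}

\begin{proposition}[Bounded width]\label{width}
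For every $\eps\in(0,P_M)$ there are $T\geq1$ and $N>0$ such that, for all large $t$,
\[
P\ge P_M-\eps\quad\text{on }B_{R_+(t-T)+1}\times[t,\infty),\qquad\text{and}\qquad B_{R_+(t)-N}\subset B_{R_+(t-T)+1}.
\]
\end{proposition}
\begin{proof}
By \eqref{H} there is $T_1$ with the following property: if $P\ge P_M/2$ on $B_r$ at some time, with $r\ge1$, then $P\ge P_M/2$ on $B_{r+1}$ at all times at least $T_1$ later. Put
\[
v:=1/T_1,\qquad p:=\min\{v^2/(4C_F),P_M/2\},\qquad r(t):=\max\{|x|:P(x,t)\ge p\}.
\]
Fix $t_1$ such that $r(t)\ge2R_0+1$ for $t\ge t_1$. By Lemma~\ref{refl}(b), $P(\cdot,\tau)\ge p$ on $B_{r(\tau)-2R_0}$. We use \eqref{H} once to reach the level $P_M/2$, and then iterate the property above. This gives constants $T_2,C_1$ such that
\[
r(\tau)<r(t)-v(t-\tau)+C_1\qquad\text{for }t_1\le\tau\le t-T_2 .
\]
After adding $R_+(t_1)$ to $C_1$, the right side at $\tau=t_1$ exceeds $R_+(t_1)$. Lemma~\ref{plane} then applies on $[t_1,t-T_2]$ in every direction, and gives $R_+(t-T_2)\le r(t)+C$. By \eqref{speed}, $P(\cdot,t)\ge p$ on $B_{R_+(t)-C}$ for all large $t$. The first assertion now follows from \eqref{H}, and the second from \eqref{speed}.
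\end{proof}

\section{Lipschitz continuity}\label{lc}
The linearization of \eqref{pe} is
\[
L\psi:=\psi_t-kP\Delta\psi-2\nabla P\cdot\nabla\psi-\big(k\Delta P+F'(P)\big)\psi .
\]
In $\Omega$ the pressure is locally $C^{2+\alpha,1+\alpha/2}$, its first derivatives are strong solutions of $L\psi=0$, and
\begin{equation}\label{LP}
LP=-P_t+2F-PF'=-P_t+O(P).
\end{equation}
The following inequality is an infinitesimal form of the inf-convolution method used in \cite{KZ}.

\begin{lemma}\label{boch}
Let $P$ be a smooth positive solution, $V(x)$ a smooth vector field and $\varphi(x)$ a smooth function. Where $\varphi>0$ and $\nabla P\ne0$, set $\nu:=\nabla P/|\nabla P|$ and $E_{ij}:=\partial_iV^j+\nu_j\partial_i\varphi$. Then
\[
L\big(V\cdot\nabla P+\varphi|\nabla P|\big)\le-2E(\nu,\nu)(P_t-F)+CP|\nabla P|\Big(|\Delta V|+|\Delta\varphi|+\frac{|E|^2}{\varphi}\Big),
\]
with $C=C(n,m)$.
\end{lemma}
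\begin{proof}
Let $S^2:=|D^2P|^2-|D^2P\,\nu|^2$. From $L\partial_jP=0$ we get $L|\nabla P|=-kPS^2/|\nabla P|$. By the product rule, the left side equals
\[
-2E(\nu,\nu)|\nabla P|^2-2kP\,E:D^2P-\frac{k\varphi PS^2}{|\nabla P|}-kP\big(\Delta V\cdot\nabla P+|\nabla P|\Delta\varphi\big).
\]
In an orthonormal frame containing $\nu$, every entry of $D^2P$ other than $\partial_{\nu\nu}P$ is at most $S$ in modulus. Hence $E:D^2P=E(\nu,\nu)\Delta P+O(|E|S)$. We conclude with $kP\Delta P+|\nabla P|^2=P_t-F$ and Young's inequality.
\end{proof}

Fix $\delta>0$, and let $d_K:=\operatorname{dist}(\cdot,K)$. By Lemmas~\ref{ab} and~\ref{inv} there are $\eps_0,c>0$ such that
\begin{equation}\label{core}
P\ge c\quad\text{on }\{d_K\le4\eps_0\}\times[T_K+\delta/4,\infty).
\end{equation}
From now on, constants may depend on $n,m,G,\rho_0,\delta$, but never on the point or the time considered.

\paragraph{Upper bounds.}
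The next estimate descends from the scaling argument of \cite{CVW}. For $g\equiv0$, a version based on $\nabla d_K$ is described in a remark in \cite{LWZ}. To obtain uniformity, we place the inner boundary at a bounded distance behind the front.

\begin{lemma}\label{up}
In $\Omega\cap\{t\ge T_K+\delta\}$ we have $P_t\le C(P+|\nabla P|)$ and $|\nabla P|+|P_t|\le C$.
\end{lemma}
\begin{proof}
\emph{Step 1.} The function $d:=d_K*\eta_{\eps_0}$ is smooth, convex and $1$-Lipschitz, and $d_K\le d\le d_K+\eps_0$. On $\{d\ge2\eps_0\}$ we have $|D^2d|+|D^3d|\le C/d$. For $\bar x\in K$, convexity gives $\nabla d(x)\cdot(x-\bar x)\ge d(x)-\eps_0$. Hence, by Lemma~\ref{refl}(a),
\begin{equation}\label{kap}
-\nabla d\cdot\nabla P\ge\kappa|\nabla P|\quad\text{on }\{d\ge2\eps_0\},\qquad \kappa:=\frac{\eps_0}{2\eps_0+\operatorname{diam}K}.
\end{equation}
Let $t_1\ge T_K+\delta/2$. There is $\lambda=\lambda(t_1)\ge2\eps_0$ such that
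\[
P\ge c\ \text{ on }\{d\le\lambda+\eps_0\}\times[t_1-\delta/4,t_1+1],\qquad \Omega(t_1+1)\subset\{d\le\lambda+C\}.
\]
For bounded $t_1$, take $\lambda=2\eps_0$ and use \eqref{core}. For large $t_1$, take $\lambda=R_+(t_1)-C$ and use Proposition~\ref{width} and \eqref{speed}. Interior estimates give
\begin{equation}\label{inner}
|\nabla P|+|P_t|\le C_1P\quad\text{on }\{d\le\lambda\}\times[t_1,t_1+1].
\end{equation}
The same holds for the approximations issued at $0$, when $\eps$ is small. We work with these in Step 2.

\emph{Step 2.} Let $V:=(1+d-\lambda)\nabla d$. On $\{d\ge\lambda\}$, the derivatives $DV$ and $\Delta V$ are bounded independently of $\lambda$. By \eqref{kap} and convexity, $-V\cdot\nabla P\ge\kappa|\nabla P|$ and $DV(\nu,\nu)\ge\kappa^2$. Consider
\[
Z:=-V\cdot\nabla P-\kappa|\nabla P|+bP-aP_t,\qquad a:=\tfrac{\kappa^2}2(t-t_1),\quad b:=\tfrac{\kappa^2}4+N(t-t_1),
\]
on $\{d\ge\lambda\}\times[t_1,t_1+\tau]$. The constant $N$ is fixed below. We then choose $\tau\le\min\{1,\delta/2\}$ so small that $b\le\kappa^2/2$ and $a(C_1+C_F)<\kappa^2/4$.

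Since $Z\ge bP-aP_t$, we have $Z>0$ at $t=t_1$, on $\{d=\lambda\}$, and for large $|x|$. Suppose that $Z$ has a first zero $(x_2,t_2)$. There $P_t>0$. Also $\nabla P\ne0$ there. Otherwise the smooth function $Z+\kappa|\nabla P|\ge\kappa|\nabla P|$ would vanish to second order at $x_2$. This would force $D^2P=0$, hence $P_t=F$ and $Z=bP-aF>0$.

Thus $Z$ is smooth near $(x_2,t_2)$, and $LZ\le0$ at this point. On the other hand, Lemma~\ref{boch}, \eqref{LP} and \eqref{AB} give
\[
LZ\ge(2\kappa^2-b-a')P_t+(N-C)P-CP|\nabla P|\ge\kappa^2|\nabla P|^2-CP|\nabla P|+(N-C)P .
\]
The right side is positive if $N$ is large. Hence $Z>0$.

\emph{Step 3.} Take $t=t_1+\tau$ and let $\eps\to0$. As $|V|\le C$ on $\Omega(t)\cap\{d\ge\lambda\}$, we obtain $P_t\le C(P+|\nabla P|)$ there. By \eqref{inner} the same holds on $\{d\le\lambda\}$. Together with \eqref{AB}, this bounds $|\nabla P|$ and $|P_t|$.
\end{proof}

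Thus $P$ is Lipschitz for $t\ge T_K+\delta$. At a point with $P(x,t)=z>0$, the function $z^{-1}P(x+z\,\cdot,t+z\,\cdot)$ is Lipschitz and bounded below on a cylinder of fixed size. It is therefore bounded in $C^{2+\alpha,1+\alpha/2}$ on a smaller one. We call this the \emph{scaled interior estimate}. In particular,
\begin{equation}\label{int}
P|D^2P|\le C .
\end{equation}

\paragraph{Non-degeneracy near the free boundary.}
\begin{lemma}\label{low}
Let $t_1\ge t_*>0$, and suppose that $P(\cdot,t_1)=0$ on $B_{2r}(x_0)$. For every $T>0$ there is $C=C(r,T,t_*)$ such that
\[
|\nabla P|\le C(P_t+CP)\quad\text{in }\Omega\cap\big(B_r(x_0)\times[t_1,t_1+T]\big).
\]
\end{lemma}
\begin{proof}
We use the approximations issued at $t_1$. By \eqref{AB}, the function $Y:=P_t+(C_0+1)P$ satisfies $Y\ge|\nabla P|^2+P$. Hence $|P_t|+P+P|\nabla P|\le CY$, and $LY\ge-CY$ by \eqref{LP}.

Let $\varphi$ be the square of a cut-off function that equals $1$ on $B_r(x_0)$ and is supported in $B_{3r/2}(x_0)$. Set
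\[
Z:=e^{N(t-t_1)}Y-\varphi|\nabla P| .
\]
Then $Z>0$ at $t=t_1$, and wherever $\varphi|\nabla P|=0$. At a first zero of $Z$ we would have $LZ\le0$. But Lemma~\ref{boch} with $V=0$ gives $LZ\ge(N-C)e^{N(t-t_1)}Y>0$ for large $N$. Hence $Z>0$, and we let $\eps\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t1}}]
The upper bounds are Lemma~\ref{up}, which we may also apply with $\delta/2$ in place of $\delta$. For the lower bounds we pass through linear growth and Harnack's inequality, as in \cite{CVW,KZ,LWZ}. Let $(x_0,t_0)\in\Gamma$ with $t_0\ge T_K+\delta$.

\emph{Step 1.} By \eqref{core}, $d_K(x_0)>4\eps_0$. Rotate so that $\mu:=-\nabla d_K(x_0)=e_n$. Lemma~\ref{refl}(a) gives $\partial_nP\ge c|\nabla P|$ in $B_{2\eps_0}(x_0)$, and so $|P_t|\le C(P+\partial_nP)$. Integrating along segments in a cylinder of fixed size around $(x_0,t_0)$, we get
\begin{equation}\label{cone}
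P(y',x_n',t')\le CP(y,x_n,t)\qquad\text{if }x_n-x_n'\ge C(|y-y'|+|t-t'|).
\end{equation}
In a smaller cylinder, $\Omega$ is therefore the region above a Lipschitz graph $x_n=f_0(y,t)$.

If $t_0$ is large, Proposition~\ref{width} gives $|x_0|>R_+(t_0-T)+1$, so $P(\cdot,t_0-T)=0$ on $B_1(x_0)$. If $t_0$ is bounded, then $P(\cdot,t_*)=0$ on $B_{2\eps_0}(x_0)$ for a fixed small $t_*$. In both cases Lemma~\ref{low} gives
\begin{equation}\label{adv}
|\nabla P|\le C_2(P_t+C_2P)
\end{equation}
in $\Omega\cap A_r(x_0,t_0)$, with uniform $r$ and $C_2$.

\emph{Step 2.} Let $(x_1,t_1)\in\Gamma$ be close to $(x_0,t_0)$, and let $h$ be small. By \eqref{adv}, $e^{C_2t}P$ is nondecreasing in the directions $(e,C_2)$ with $|e|\le1$. Hence $P(\cdot,t_1-C_2h)=0$ on $B_h(x_1)$. On $D:=B_h(x_1)\times[t_1-C_2h,t_1+C_2h]$ consider
\[
Q:=a\Big(|x-x_1|-\frac h2+\frac{t-t_1+C_2h}{8C_2}\Big)_+ .
\]
It vanishes for $|x-x_1|\le h/4$. Where it is positive,
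\[
\N[Q]\ge a\Big(\frac1{8C_2}-4k(n-1)a-a-C_Fh\Big)\ge0,
\]
provided $a$ is a small constant and $h$ is small. If $P\le ah/2$ on $D$, then $P\le Q$ on $D$. This is impossible, because $(x_1,t_1)\in\partial\Omega$. So $\max_DP>ah/2$, and \eqref{cone} gives $P(x_1+Che_n,t_1)\ge ch$. We have proved that $P\ge c\,(x_n-f_0(y,t))$ near $(x_0,t_0)$.

\emph{Step 3.} Let $z:=P(x,t)>0$. Put $h:=z/(8\Lambda)$, where $\Lambda$ is the Lipschitz constant of $P$, so that $P(x,t-h)\ge7z/8$. Let $I$ be the vertical segment from $x$ down to a point where $P(\cdot,t-h)=z/2$. By Step 2 its length is at most $Cz$. Thus $\partial_nP\ge c$ somewhere on $I\times\{t-h\}$.

On $\{\operatorname{dist}(\cdot,I)\le h\}\times[t-2h,t]$ we have $z/4\le P\le2z$. After scaling by $z$, the operator $L$ is uniformly parabolic there, with bounded coefficients by \eqref{int}. Harnack's inequality for $\partial_nP\ge0$ gives $\partial_nP(x,t)\ge c$. Finally, \eqref{AB} gives $P_t\ge c$ in a smaller cylinder.
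\end{proof}

\section{$C^\infty$ regularity of free boundary}\label{fb}
Move $(x_0,t_0)$ to the origin and take $\mu=e_n$. Following \cite{DH,Ko}, define $f$ by $P(y,f(y,z,t),t)=z$. By Theorem~\ref{t1}, $f$ is Lipschitz, with $\Lambda^{-1}\le f_z\le\Lambda$, on a box of fixed size
\[
\B_r:=\{|y|<r,\ 0<z<r,\ |t|<r\}.
\]
We identify points of $\Omega$ with their images, and write $D=(\nabla_y,\partial_z)$ and $J:=1+|\nabla_yf|^2$. Equation \eqref{pe} becomes
\begin{equation}\label{hod}
f_t=kz\,a^{ij}f_{ij}-\frac J{f_z}-F(z)f_z,\qquad
a^{ij}f_{ij}:=\Delta_yf-\frac{2\nabla_yf\cdot\nabla_yf_z}{f_z}+\frac{Jf_{zz}}{f_z^2}.
\end{equation}
The matrix $a^{ij}=a^{ij}(Df)$ is uniformly elliptic. The linearization of \eqref{hod} is
\[
\mathcal Lv=v_t-kz\,a^{ij}v_{ij}-b^iv_i,
\]
where $b$ is a smooth function of $Df$, $zD^2f$ and $F(z)$, and $b^n=J/f_z^2+O(z|D^2f|+z)$. These coefficients are bounded by \eqref{int}. Moreover, $L\psi=0$ is equivalent to $\mathcal L(\psi/\partial_nP)=0$.

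We shall use the identity
\begin{equation}\label{mult}
\N[(1+q)\Phi]=q'\Phi-q(1+q)\Phi_t+(1+q)^2\N[\Phi]+(1+q)^2F(\Phi)-F((1+q)\Phi),
\end{equation}
valid for $q=q(t)$.

\paragraph{H\"older continuity of the gradient.}
The next lemma plays the role of the improvement of monotonicity in \cite{CW}, and needs only one barrier.

\begin{lemma}\label{harn}
There are $h_0,\vartheta,c>0$ with the following property. If $h\le h_0$, $e\in\R^{n+1}$ is a space-time vector, and $\partial_eP\ge0$ in $\B_h$, then
\[
\inf_{\B_{\vartheta h}}\partial_eP\ge c\,\partial_eP(X_h),\qquad X_h:=(y,z,t)=(0,h/2,-h/2).
\]
\end{lemma}
\begin{proof}
Replace $P(X)$ by $P(hX)/h$. This turns $\B_h$ into $\B_1$ and preserves the bounds of Theorem~\ref{t1} and \eqref{int}. The new reaction has Lipschitz constant $O(h)$. Fix $b=b(\Lambda)$ such that $\Omega\cap A_{2b}\subset\B_{1/4}$, with cylinders centered at the origin. Take a smooth function $\chi$ with $|\chi|\le1$, $\chi=1$ on $A_{b/2}$ and $\chi=-1$ near $\partial A_b$. For small $\eps>0$, set
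\[
\Phi(x,t):=P(x+\eps\sigma\chi(x,t)e_n,t),\qquad Q:=(1+\eps)\Phi .
\]
The chain rule and \eqref{int} give $\N[\Phi]=O(\eps\sigma)$ and $\Phi_t\ge\Lambda^{-1}-C\eps\sigma$ in $\{\Phi>0\}$. By \eqref{mult},
\[
\N[Q]\le\eps(-\Lambda^{-1}+C\sigma+Ch)<0\quad\text{in }\{Q>0\},
\]
once the constants $\sigma$ and $h_0$ are fixed small enough.

We may assume that $\partial_eP(X_1)>0$. Harnack's inequality for $\mathcal L$ in $\B_1\cap\{z>\sigma/(4\Lambda)\}$ gives
\[
\partial_eP\ge\omega:=c_1\partial_eP(X_1)\quad\text{on }A_{2b}\cap\{P\ge\sigma/(2\Lambda)\}.
\]
On $\partial A_b$ we have $Q\le(1+\eps)(P-\eps\sigma/\Lambda)_+$. So $Q\le P$ where $P\le\sigma/\Lambda$, and $Q\le P+\eps$ elsewhere. In both cases $Q(X)\le P(X+\eps e/\omega)$ for small $\eps$. By comparison, this inequality holds in $A_b$. Differentiating at $\eps=0$, we find
\[
\partial_eP/\omega\ge P+\sigma\partial_nP\ge\sigma/\Lambda\quad\text{in }\Omega\cap A_{b/2}.
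\]
This set contains a box $\B_\vartheta$.
\end{proof}

With $w:=1/f_z$, equation \eqref{hod} reads
\begin{equation}\label{ode}
kzw_z+w=H:=J^{-1}\Big(-f_t+kz\big(\Delta_yf-2w\nabla_yf\cdot\nabla_yf_z\big)-\frac Fw\Big).
\end{equation}
Since $w$ is bounded,
\begin{equation}\label{avg}
w(y,z,t)=\frac1k\int_0^1\sigma^{1/k-1}H(y,\sigma z,t)\,d\sigma .
\end{equation}

\begin{lemma}\label{c1a}
For some $\alpha>0$, the functions $f_t$, $Df$ and $zD^2f$ are bounded in $C^\alpha$ on the closure of a box of fixed size. On $\{z=0\}$ we have $zD^2f=0$ and $P_t=|\nabla P|^2$.
\end{lemma}
\begin{proof}
Let $u$ be $f_t$ or a component of $\nabla_yf$. The functions $\sup_{\B_h}u-u$ and $u-\inf_{\B_h}u$ have the form $\partial_eP/\partial_nP$. One of them is at least $\frac12\osc_{\B_h}u$ at $X_h$. Lemma~\ref{harn} therefore gives
\[
\osc_{\B_{\vartheta h}}u\le(1-c)\osc_{\B_h}u .
\]
The same holds around every nearby boundary point, so $u$ oscillates by at most $Ch^\alpha$ on boundary boxes of size $h$.

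By the scaled interior estimate, $\mathcal L$ has H\"older coefficients at scale $z$. Schauder's estimate for $\mathcal Lu=0$ gives $|Du|+|u_t|\le Cz^{\alpha-1}$. Consequently $H=H_0(y,t)+O(z^\alpha)$, where $H_0=-f_t/J$ at $z=0$. By \eqref{avg} and \eqref{ode}, $w=H_0+O(z^\alpha)$ and $zw_z=O(z^\alpha)$. The identity $w=H_0$ at $z=0$ is $P_t=|\nabla P|^2$.

All second derivatives of $f$ in $(y,z,t)$ are now $O(z^{\alpha-1})$, so $f\in C^{1,\alpha}$. Finally, $zD^2f=O(z^\alpha)$. By the scaled interior estimate, this function varies by at most $C(|X-X'|/z)^{\alpha/2}$ between points with $|X-X'|\le cz$. These two bounds give its H\"older continuity, with a smaller exponent.
\end{proof}

\paragraph{Higher regularity.}
Let $C_s^\alpha$ be the H\"older space for the cycloidal distance
\[
\frac{|y-y'|+|z-z'|}{\sqrt z+\sqrt{z'}+\sqrt{|y-y'|}}+\sqrt{|t-t'|}.
\]
On bounded boxes it is an algebra containing the Euclidean space $C^\alpha$. We write $v\in C_s^{2+\alpha}$ if $v,v_t,Dv,zD^2v\in C^\alpha_s$; in that case $zD^2v=0$ on $\{z=0\}$.

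We use the Schauder estimate of \cite{DH,Ko}. For variable coefficients and all dimensions it is the localized form of \cite[Theorem 1.1]{FP}; see Section 3 of that paper. \emph{Let $\mathcal L$ have the above form, with $a^{ij},b^i\in C^\alpha_s(\overline\B_r)$, $(a^{ij})$ uniformly elliptic, and $b^n\ge c>0$ on $\{z=0\}$. Then, for $r'<r$ and $v\in C_s^{2+\alpha}(\overline\B_r)$,}
\begin{equation}\label{sch}
\|v\|_{C_s^{2+\alpha}(\overline\B_{r'})}\le C\big(\|\mathcal Lv\|_{C_s^\alpha(\overline\B_r)}+\|v\|_{L^\infty(\B_r)}\big).
\end{equation}
The constant depends only on $n,\alpha,r,r'$ and the stated bounds for the coefficients.

\begin{proof}[\textbf{Proof of Theorem~\ref{t2}}]
By Lemma~\ref{c1a}, $f\in C_s^{2+\alpha}$. Equation \eqref{hod} is invariant under translations in the tangential variables $(y,t)$. Hence the tangential difference quotients of $f$ solve homogeneous equations that satisfy the hypotheses of \eqref{sch} uniformly. They are bounded, so $\nabla_yf,f_t\in C_s^{2+\alpha}$.

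Suppose that all tangential derivatives of order at most $j$ lie in $C_s^{2+\alpha}$, and let $v$ be one of order $j$. Then $\mathcal Lv$ is a smooth function of $Du$ and $zD^2u$, where $u$ ranges over tangential derivatives of order less than $j$. No derivative of $F$ appears. The tangential difference quotients of $\mathcal Lv$ and of the coefficients of $\mathcal L$ are thus bounded in $C_s^\alpha$. Applying \eqref{sch} to the difference quotients of $v$ completes the induction. So all tangential derivatives of $f$ are bounded in $C_s^{2+\alpha}$ on a fixed box. This proves (1), with $f_0=f(\cdot,0,\cdot)$.

For (2), let $\mathcal T^\gamma$ be the algebra of functions whose tangential derivatives of all orders are bounded in $C^\gamma$ as functions of $z$. Here $C^0$ is read as $L^\infty$. We know that $w,zw_z\in\mathcal T^0$. By \eqref{ode}, $H_z$ is a smooth function of $z$, $G(z)$, $F'(z)$ and tangential derivatives of $f$, $w$ and $zw_z$. For the last term of $H$ this follows from
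\[
(F/w)_z=F'/w-kG\,zw_z/w^2 .
\]
So if $w,zw_z\in\mathcal T^\gamma$ and $G,F'\in C^\gamma$, then $H_z\in\mathcal T^\gamma$. By \eqref{avg} and \eqref{ode}, $w_z$ and $(zw_z)_z$ also belong to $\mathcal T^\gamma$.

With $\gamma=0$, this shows that $f\in C^{1,1}$ and that $w,zw_z$ lie in $\mathcal T^{\gamma'}$ for all $\gamma'<1$. Under the additional hypothesis in (2), iteration gives $w\in\mathcal T^{1+\gamma}$, so $f\in C^{2+\gamma}$. Inverting the change of variables proves (2). All the constants are independent of $(x_0,t_0)$.
\end{proof}

\section{Asymptotic shape of free boundary}\label{as}
In this section $G'(P_M)<0$. For large $t$, the set $\Omega(t)$ contains $B_{2R_0}$. By Lemma~\ref{refl}(a) and Theorem~\ref{t2}, it is star-shaped and the normal lines to its boundary meet $B_{R_0}$. Its boundary is therefore a smooth radial graph $r=R(\theta,t)$, with
\begin{equation}\label{lipR}
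|\nabla_\theta R|\le2R_0 .
\end{equation}

\paragraph{Limit fronts.}
Let $(x_j,t_j)\in\Gamma$ with $t_j\to\infty$. Rotate so that $x_j=-|x_j|e_n$, and then translate $(x_j,t_j)$ to the origin. A subsequence of the resulting solutions converges locally uniformly to a function $U$ on $\R^n\times\R$. We call $U$ and its translates \emph{limit fronts}.

By Lemma~\ref{refl}(a), $U=U(x_n,t)$ and $\partial_nU\ge0$. The estimates of Sections~\ref{lc} and~\ref{fb} pass to the limit, and $\{U>0\}=\{x_n>h(t)\}$ for a smooth function $h$. The limit fronts with $h(0)=0$ form a compact family. By Lemma~\ref{inv} and Proposition~\ref{width}, $U\le P_M$, and $U\to P_M$ as $x_n-h(t)\to\infty$, uniformly in $t$ and $U$. Interior estimates then allow us to fix $N$ such that
\begin{equation}\label{back}
k\Delta U+F'(U)\le\tfrac12F'(P_M)<0\qquad\text{for }x_n-h(t)\ge N .
\end{equation}
By the strong maximum principle, $\partial_nU>0$ in $\{U>0\}$. By compactness, $\partial_nU\ge c$ on the strip $S:=\{0<x_n-h(t)\le N\}$.

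Call $\psi$ \emph{admissible} for $U$ if it is a bounded solution of $L\psi=0$ in $\{U>0\}$, with $L$ the linearization at $U$, and if $\psi/\partial_nU$ is locally $C_s^{2+\alpha}$ up to $z=0$. By \eqref{sch} and interior estimates, bounded families of admissible functions are compact. The next argument is in the spirit of the Liouville theorems for fronts in \cite{BH,DQZ}.

\begin{lemma}\label{sup}
Let $\psi$ be admissible for $U$, and let $\lambda:=\sup_S\psi/\partial_nU$. Then $\psi\le\lambda\partial_nU$ in $\{U>0\}$. Moreover, some sequence of translates of $(U,\psi)$ converges to a pair $(\tilde U,\tilde\psi)$ with $\tilde\psi=\lambda\partial_n\tilde U$ for $t\le0$.
\end{lemma}
\begin{proof}
The function $\lambda\partial_nU-\psi$ is a bounded solution of the linearized equation, and is nonnegative on $S$. By \eqref{back} and the maximum principle, it is at least $-Ce^{-c(t-t')}$ for every $t'<t$. Hence it is nonnegative.

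Translate along a maximizing sequence and pass to the limit. Then $v:=\lambda-\tilde\psi/\partial_n\tilde U\ge0$ solves $\mathcal Lv=0$ and vanishes at a point $(y,z,t)=(0,z_0,0)$. If $v$ vanishes at some point with $z>0$ and $t\le0$, then it vanishes at all earlier times, and a shift in time finishes the proof.

Otherwise $z_0=0$, and $v>0$ for $z>0$, $t\le0$. On $\{|y|\le1,\ 0\le z\le\sigma,\ -1\le t\le0\}$ consider
\[
\underline v:=z+\sigma(1-2|y|^2+2t).
\]
For small $\sigma$ we have $\mathcal L\underline v=-b^n+O(\sigma)<0$. Also $\underline v\le0$ where $|y|=1$ or $t=-1$, and $\eps\underline v\le v$ on $\{z=\sigma\}$ for some $\eps>0$. At a negative minimum of $v-\eps\underline v$ we would have $\mathcal L(v-\eps\underline v)\le0$. This is true on $\{z=0\}$ as well, since there the second-order terms vanish, $b^n>0$ and the $z$-derivative is nonnegative. But $\mathcal L(v-\eps\underline v)>0$, so there is no negative minimum. Hence $v(0)\ge\eps\sigma>0$, a contradiction.
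\end{proof}

\begin{lemma}\label{wave}
Problem \eqref{tw} has exactly one solution $(c_*,w)$. Every limit front is a translate of $\phi(-x_n-c_*t)$. Consequently
\begin{equation}\label{prof}
\sup_{x\ne0}\big|P(x,t)-\phi\big(|x|-R(x/|x|,t)\big)\big|\to0\qquad\text{as }t\to\infty .
\end{equation}
\end{lemma}
\begin{proof}
Let $(c_1,w_1)$ and $(c_2,w_2)$ solve \eqref{tw}. Define $\Psi_{12}$ like $\Psi$ in \eqref{beta}, with $w_1w_2$ in place of $w^2$. Then
\[
\big(\Psi_{12}(w_1-w_2)\big)'=\frac{(c_1-c_2)\Psi_{12}}{kz}.
\]
The function $\Psi_{12}(w_1-w_2)$ tends to zero at both endpoints. Hence $c_1=c_2$ and $w_1=w_2$.

Now apply Lemma~\ref{sup} to $\psi=U_t$. For $t\le0$, the limit $\tilde U$ is a function of $x_n+\lambda t$. Expressed as a function of $z=\tilde U$, its slope solves \eqref{tw} with speed $\lambda$. This proves existence, and shows that $\lambda=c_*=w(0)>0$ and $U_t\le c_*\partial_nU$. The choice $\psi=-U_t$ gives the opposite inequality. So $U$ is a translate of the wave.

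This yields \eqref{prof} at bounded distance from the free boundary. Farther inside, \eqref{prof} follows from Proposition~\ref{width} and Lemma~\ref{inv}.
\end{proof}

\paragraph{Position of the free boundary.}
We use barriers of Fife-McLeod type \cite{FM}. They are built on a first-order approximation of the convected waves of \cite{DQZ}, with an angular shift inserted as in \cite{Ya,RRR}.

Near $P_M$, the function $F$ is comparable to $P_M-z$, and so is $w$. Indeed, suppose that $w>C(P_M-z)$ at a point close to $P_M$, with $C$ large. Then \eqref{tw} gives $w'>0$ from that point on, contrary to $w(P_M)=0$. If instead $w<c(P_M-z)$ with $c$ small, then $w'<-1$ from that point on, and $w$ vanishes before $P_M$.

Define
\[
\omega(z):=\frac1{\Psi(z)}\int_0^z\Psi(\sigma)\Big(1-\frac{\beta}{k\sigma}\Big)d\sigma,
\qquad\text{so that}\qquad kz\omega'+\Big(1-\frac F{w^2}\Big)\omega=kz-\beta .
\]
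The function $\omega$ is bounded near $0$. By the choice of $\beta$, the integral over $(0,P_M)$ vanishes. Since $z^{-1/k}\Psi$ decreases, it follows that $|\omega|\le C(P_M-z)$. Hence $|\omega|\le Cw$.

For small $\eps$, the function $W_\eps:=w+\eps\omega$ is therefore comparable to $w$, the function $zW_\eps'$ is bounded, and
\begin{equation}\label{corr}
kzW_\eps'+W_\eps+F/W_\eps=c_*+\eps(kz-\beta)+O(\eps^2).
\end{equation}
Define $\phi_\eps$ like $\phi$, with $W_\eps$ in place of $w$. Differentiating $-\xi=\int_0^{\phi_\eps(\xi)}dz/W_\eps$ gives, for $\xi<0$,
\begin{equation}\label{dec}
|\partial_\eps\phi_\eps(\xi)|\le C|\xi|W_\eps(\phi_\eps(\xi)),\qquad W_\eps(\phi_\eps(\xi))+P_M-\phi_\eps(\xi)\le Ce^{-c|\xi|}.
\end{equation}

Let $\chi$ be a smooth nondecreasing function equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. Given $\sigma\in C^2(\mathbb S^{n-1})$ and a function $\zeta(t)$, put
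\[
\eps(t):=\frac{n-1}{c_*t},\qquad \xi:=|x|-\ell(t)-\sigma\Big(\frac x{|x|}\Big)-\zeta(t),\qquad
\Phi:=P_M+\chi\Big(\frac{|x|}{c_*t}\Big)\big(\phi_{\eps(t)}(\xi)-P_M\big).
\]

\begin{lemma}\label{bar}
There are $\delta_0,\lambda,B>0$, independent of $\sigma$, and a time $T_\sigma$, with the following property. For $T\ge T_\sigma$ and $0<\delta\le\delta_0$, let
\[
q:=\pm\big(\delta e^{-\lambda(t-T)}+t^{-3/2}\big),\qquad \zeta:=\pm\delta+B\int_T^tq,\qquad Q^\pm:=(1+q)\Phi .
\]
Then $Q^+$ is a supersolution and $Q^-$ is a subsolution for $t\ge T$. Moreover $|\zeta|\le C(\delta+T^{-1/2})$, with $C$ independent of $\sigma$.
\end{lemma}
\begin{proof}
The bound on $\zeta$ is immediate. Write $W:=W_{\eps(t)}(\Phi)$. For $|x|\ge c_*t/2$ we have
\[
|\nabla\xi|^2=1+O(t^{-2}),\qquad \Delta\xi=\eps(t)+O\big(t^{-2}(|\xi|+\log t)\big),\qquad \ell'=c_*-\beta\eps(t).
\]
Together with \eqref{corr} and \eqref{dec}, these give, in $\{\Phi>0\}$,
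\[
\N[\Phi]=\zeta'W+O(t^{-2}\log t),\qquad \Phi_t=(\ell'+\zeta')W+O(t^{-2}).
\]
The same formulas hold for $|x|\le c_*t/2$, where all terms are exponentially small in $t$.

Write $(1+q)^2F(\Phi)-F((1+q)\Phi)=q\Theta$. The function $\Theta$ is bounded, and it tends to $-P_MF'(P_M)>0$ as $\Phi\to P_M$ and $q\to0$. By \eqref{mult} and $\zeta'=Bq$,
\[
\frac{\N[Q^\pm]}q=\frac{q'}q\Phi+\Theta+(1+q)(B-\ell')W+O(t^{-1/2}\log t).
\]
Choose $\delta_0\le\frac14$, $\lambda>0$ and $p<P_M$ such that $\Theta\ge2\lambda P_M$ whenever $\Phi\ge p$ and $|q|\le2\delta_0$. Since $W\ge c$ for $\Phi\le p$, we can then choose $B>c_*$ such that $\Theta+\frac12(B-c_*)W\ge2\lambda P_M$ throughout $\{\Phi>0\}$. For large $T$ we have $|q|\le2\delta_0$ and $q'/q\ge-\lambda$. Hence $\N[Q^\pm]/q\ge\lambda P_M-o(1)>0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t3}}]
\emph{Step 1. $R-\ell$ is bounded.} Take $\sigma=0$ and $\delta=\delta_0$. For fixed $T$, the function $Q^-(\cdot,T)$ has compact support and is at most $(1-\delta_0)P_M$. By Lemma~\ref{inv}, it lies below $P(\cdot,T')$ for some $T'$.

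For the upper bound, fix $T''$ with $P(\cdot,T'')\le(1+\delta_0)P_M$. Then $P(\cdot,T'')\le Q^+(\cdot,T)$ for large $T$. A shift in time changes $\ell$ by a bounded amount. So comparison gives $|R(\theta,t)-\ell(t)|\le C$ for large $t$.

\emph{Step 2. Convergence.} By Step 1 and \eqref{lipR}, there are times $t_j\to\infty$ and a Lipschitz function $s$ such that $R(\cdot,t_j)-\ell(t_j)\to s$ uniformly. Let $\delta\in(0,\delta_0]$, and choose a smooth $\sigma$ with $|\sigma-s|\le\delta/4$. For $T=t_j$ with $j$ large, we have $T\ge T_\sigma$ and $|R(\cdot,T)-\ell(T)-\sigma|\le\delta/2$.

At time $T$, abbreviate $\bar\phi:=\phi(|x|-R)$. Since $\phi$ is nonincreasing and $\phi_\eps\to\phi$ uniformly, we have, as $j\to\infty$,
\begin{align*}
Q^+&\ge\bar\phi+\delta\phi(-\delta/2)-o(1)&&\text{on }\{P>0\},\\
Q^-&\le\bar\phi-\delta\phi(-\delta/2)+o(1)&&\text{on }\{Q^->0\}.
\end{align*}
By \eqref{prof}, $Q^-\le P\le Q^+$ at time $T$ if $j$ is large. By comparison, this holds for all $t\ge T$. The free boundaries of $Q^\pm$ are at $|x|=\ell+\sigma+\zeta$, so
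\[
|R(\theta,t)-\ell(t)-s(\theta)|\le C(\delta+T^{-1/2})\qquad\text{for }t\ge T .
\]
As $\delta$ is arbitrarily small and $T$ arbitrarily large, $R-\ell\to s$ uniformly. With \eqref{prof}, this proves (1).

\emph{Step 3. Convexity.} Let $(x_j,t_j)\in\Gamma$ with $t_j\to\infty$. Rotate, without translating, so that $x_j=-|x_j|e_n$. For $i<n$, set
\[
\psi_j:=x_n\partial_iP-y_i\partial_nP .
\]
By rotational invariance, $L\psi_j=0$. By Lemma~\ref{refl}(a), $x\wedge\nabla P=\bar x\wedge\nabla P$ with $\bar x\in K$. Hence $|\psi_j|\le R_0|\nabla P|\le C$ outside $K$. In the variables $(y,z,t)$,
\[
\psi_j/\partial_nP=-(ff_{y_i}+y_i).
\]
This function lies in $C_s^{2+\alpha}$, with bounds independent of $j$ by \eqref{sch}. After translating $(x_j,t_j)$ to the origin, a subsequence of $\psi_j$ therefore converges to a function $\psi$ that is admissible for the planar wave $U$.

Let $e\in\R^{n-1}\times\{0\}$. The function $\psi(\cdot+e)-\psi$ is admissible too, and we apply Lemma~\ref{sup} to it. Along a further subsequence, the translates of $\psi$ converge to a bounded function $\tilde\psi$ with
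\[
\tilde\psi(\cdot+le)-\tilde\psi=l\lambda\,\partial_n\tilde U\qquad\text{for }t\le0\text{ and all }l\in\mathbb N .
\]
Boundedness forces $\lambda=0$. Thus $\psi(\cdot+e)\le\psi$ for every such $e$, and $\psi$ is independent of $y$.

Since $\partial_nU\geq c$ on $\{0<U\le p_1\}$, for large $j$ the function $f$ is defined for all $0\le z\le p_1$. By \eqref{sch} and interior estimates, $\nabla_y(\psi_j/\partial_nP)$ converges uniformly in this range. We conclude that
\[
ff_{y_iy_l}+f_{y_i}f_{y_l}+\delta_{il}\to0\qquad\text{at }y=0,\ t=t_j,\ \text{uniformly for }0\le z\le p_1 .
\]
At these points $\nabla_yf\to0$, and $f=-c_*t_j(1+o(1))$ by Step 1. Hence $c_*t_jD_y^2f$ tends to the identity matrix. The sequence $(x_j,t_j)$ was arbitrary, so the curvature formula in (2) follows.

Finally, for large $t$ and $0\le p\le p_1$, the set $\{P(\cdot,t)>p\}$ is bounded and star-shaped, and its boundary is a $C^2$ hypersurface with positive principal curvatures. It is therefore strictly convex.
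\end{proof}

\end{document}
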